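\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\renewcommand{\labelenumi}{(\roman{enumi})}
\newcommand{\OO}{\mathcal O}
\newcommand{\PP}{\mathbb P}
\newcommand{\Dp}{D_{\mathrm{perf}}}
\newcommand{\Dq}{D_{\mathrm{QCoh}}}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\title{Generation in derived categories of varieties is undecidable}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove that on every projective variety of dimension at least six, including projective space, no algorithm decides whether a perfect complex generates the derived category. The problem is decidable on smooth curves, but it is undecidable for vector bundles on a product of two curves of genus at least four. It is also undecidable for finite sets of line bundles on a fixed toric Fano variety. Thus the criterion of Ito and Olander for the powers of a line bundle has no effective counterpart for finite collections. The first result follows from a universality theorem: the representations of any finitely presented group are realized in a Verdier quotient of the derived category of the given variety.
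\end{abstract}

\tableofcontents

\section{Introduction}

A perfect complex $G$ on a variety $X$ \emph{generates} if every perfect complex can be built from it by shifts, cones and direct summands. A generator identifies the derived category of $X$ with that of a dg algebra, and it allows many statements about all complexes to be tested on one. Generators always exist \cite{BV}, and on a projective variety of dimension $n$ one can take $\OO\oplus\cdots\oplus\OO(n)$ \cite{Or09}. Often, however, the candidate is dictated by the problem at hand, and one has to answer the following question.

\begin{center}
($*$)\quad\emph{Given a perfect complex $G$ on $X$, does $G$ generate?}
\end{center}

There are complete answers when tensor products are allowed. Thomason classified thick tensor ideals by their supports \cite{Th}. Answering a question of Brav \cite{Br}, Ito and Olander showed that the powers of a line bundle on a proper variety generate exactly when the bundle is big or anti-big on each subvariety, and they extended this to finitely generated subgroups of the Picard group \cite{IO}. For one line bundle on a toric variety, their condition can be checked by linear programming \cite{IZZ}.

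Much less is known about ($*$) itself. Elagin and Lunts described the finitely generated thick subcategories on smooth curves \cite{EL}. An example of de Jong, presented by Pirozhkov \cite{Pi}, shows that even on a curve $G$ may fail to generate although no nonzero bounded coherent complex is orthogonal to it. We show that in higher dimension no effective criterion exists, however simple the variety is.

\begin{theorem}\label{thmA}
Let $X$ be any projective variety.
\begin{enumerate}
\item If $\dim X\ge6$, no algorithm decides whether a given perfect complex on $X$ generates.
\item If $\dim X\ge4$, no algorithm decides whether one given perfect complex lies in the thick subcategory generated by another.
\end{enumerate}
\end{theorem}

Among smooth projective varieties, undecidability begins in dimension two.

\begin{theorem}\label{thmB}
Let $C$ and $C'$ be smooth projective curves.
\begin{enumerate}
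\item There is an algorithm deciding whether a perfect complex on $C$ generates.
\item If both curves have genus at least four, no algorithm decides whether a given vector bundle on $C\times C'$ generates.
\end{enumerate}
\end{theorem}

One might still hope for a criterion for finite sets of line bundles, at least on toric varieties. This fails even when only one of the line bundles varies.

\begin{theorem}\label{thmC}
Let $S$ be the del Pezzo surface of degree six, and let $\mathcal W$ be a recursively enumerable set of positive integers. There are an integer $r$, a finite set $\Sigma$ of line bundles on $S^r$, and a line bundle $\mathcal L$ on $S^r$ such that, for $m\ge1$,
\[
\Sigma\cup\{\mathcal L^{\otimes m}\}\text{ generates }\Dp(S^r)
\quad\Longleftrightarrow\quad m\in\mathcal W .
\]
\end{theorem}

Behind the first two theorems is a structural statement in which algorithms play no role. It is proved in Theorem \ref{main} and Proposition \ref{surface}.

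\begin{theorem}\label{thmD}
Let $X$ be a projective variety of dimension at least six, or a product of two smooth projective curves of genus at least four. Let $\Gamma$ be a finitely presented group. There is a perfect complex $G$ such that $\Dp(X)/\langle G\rangle$ is generated by an object $P$ with an action of $\Gamma$, with the following property. For every representation $U$ of $\Gamma$ there is $K\in\Dq(X)$ such that $H^*(X,K\otimes G)=0$ and $H^*(X,K\otimes P)$ is a non-empty direct sum of copies of $U$.
\end{theorem}

The closest earlier results we know are due to Neeman, Ranicki and Schofield, who obtain every finitely presented algebra, up to Morita equivalence, as a universal localization of a finite-dimensional algebra \cite{NRS}, and to Orlov, who embeds categories with full exceptional collections in derived categories of towers of projective bundles \cite{Or16}. That route produces a variety tailored to the presentation, with no control on its dimension. In Theorem \ref{thmD} the variety is fixed before the group.

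In Section \ref{sec2} we encode $\Gamma$ by a configuration of points and lines. This is the construction of Dowling \cite{Do}, in the form used by K\"uhne and Yashfe for undecidability of subspace arrangements \cite{KY}. In Section \ref{sec3} we represent the configuration by planes and curves in $\PP^4$ and show that the resulting cohomology groups can be prescribed arbitrarily. Two further dimensions allow us to make these groups detect the whole category. We then pass from projective space to every variety using the Frobenius argument behind the lim Ulrich sheaves of Ma and of Iyengar--Ma--Walker \cite{Ma,IMW}. Sections \ref{sec4} and \ref{sec5} prove Theorems \ref{thmB} and \ref{thmC}.

We do not know whether the bounds in Theorem \ref{thmA} are optimal. In particular, we do not settle ($*$) on $\PP^n$ for $2\le n\le5$.

\medskip\noindent\textbf{Conventions.}
The ground field $k$ is algebraically closed, of any characteristic. In statements about algorithms it is also computable, for example $\overline{\mathbb Q}$ or $\overline{\mathbb F}_p$, and complexes are given by finitely presented graded modules with respect to a fixed projective embedding. Tensor products of complexes are derived. We write $\langle\Sigma\rangle$ for the thick subcategory generated by $\Sigma$. Vector spaces and representations may be infinite-dimensional.

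\section{Definitions and preliminaries}\label{sec2}

\subsection{Realizations of an algebra}

For $K\in\Dq(X)$ and $T\in\Dp(X)$, put
\[
H_K(T)=\bigoplus_i H^i(X,K\otimes T).
\]
We say that $K$ \emph{annihilates} $T$ if $H_K(T)=0$. The next lemma is Neeman's localization theorem \cite[Theorem 2.1 and Lemma 2.2]{Ne}, applied to the duals of the objects involved.

\begin{lemma}\label{neeman}
A perfect complex $T$ lies in $\langle\Sigma\rangle$ if and only if every $K$ annihilating $\Sigma$ annihilates $T$. In particular, $\Sigma$ generates if and only if it is annihilated only by $K=0$.
\end{lemma}

If $K$ annihilates $G$, then $H_K$ factors through $\Dp(X)/\langle G\rangle$. To \emph{invert} a morphism $\varphi$ of this quotient will mean to replace $G$ by $G\oplus\cone(\varphi)$. The object $K$ annihilates the new $G$ exactly when $H_K(\varphi)$ is bijective.

\begin{definition}
A \emph{realization} of a $k$-algebra $A$ on $X$ consists of perfect complexes $G,P$ and a homomorphism from $A$ to the endomorphism algebra of $P$ in $\Dp(X)/\langle G\rangle$, subject to the following condition. For every left $A$-module $U$ there are $K\in\Dq(X)$ annihilating $G$, a nonzero vector space $W$, and an isomorphism of $A$-modules $H_K(P)\cong U\otimes W$. The realization is \emph{full} if $G\oplus P$ generates.
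\end{definition}

\subsection{The diagram attached to a group}

\begin{construction}\label{dowling}
Let $\Gamma$ be finitely presented. After adding generators, we may choose a finite presentation in which every relation has the form $st=u$ for generators $s,t,u$. We include a generator $e$ and the relations $se=s$ and $es=s$ for every generator $s$.

Take as \emph{points} the symbols $b_1,b_2,b_3$ and $s_{ij}$, for $s$ a generator and $1\le i<j\le3$. Take as \emph{lines} the sets
\[
l_{ij}=\{b_i,b_j\}\cup\{s_{ij}: s\text{ a generator}\},\qquad
l_{stu}=\{t_{12},s_{23},u_{13}\},
\]
with one $l_{stu}$ for each relation $st=u$. Let $\Pi$ be the poset consisting of a least element $0$, the lines and the points, where $l<b$ if $b\in l$.

A functor $N$ from $\Pi$ to an additive category is \emph{admissible} if the following maps are isomorphisms:
\begin{enumerate}
\item $N_0\to N_{b_1}\oplus N_{b_2}\oplus N_{b_3}$;
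\item $N_{l_{ij}}\to N_b\oplus N_{b'}$, for each generator $s$ and any two distinct $b,b'\in\{b_i,b_j,s_{ij}\}$;
\item $N_{l_{stu}}\to N_{t_{12}}\oplus N_{s_{23}}$, for each relation.
\end{enumerate}
\end{construction}

\begin{lemma}\label{group}
Let $N$ be admissible. Every $N_x$ is a finite direct sum of copies of $N_{b_1}$, and $\Gamma$ acts on $N_{b_1}$, compatibly with additive functors and isomorphisms of diagrams. Every representation $U$ of $\Gamma$ arises from an admissible diagram $N^U$ of vector spaces.
\end{lemma}

\begin{proof}
Use (i) to identify $N_0$ with $\bigoplus N_{b_i}$. By (ii), the map $N_0\to N_{s_{ij}}$ has the form $(v_1,v_2,v_3)\mapsto\beta v_j-\alpha v_i$ with $\alpha,\beta$ invertible. This gives the first assertion. Put $\phi^s_{ij}=\beta^{-1}\alpha$.

For a relation $st=u$, the map $(1,\phi^t_{12},\phi^s_{23}\phi^t_{12}):N_{b_1}\to N_0$ becomes zero in $N_{t_{12}}$ and in $N_{s_{23}}$. By (iii) it becomes zero in $N_{l_{stu}}$, hence in $N_{u_{13}}$. Therefore $\phi^s_{23}\phi^t_{12}=\phi^u_{13}$. The relation $ee=e$ lets us identify the three $N_{b_i}$ through the $\phi^e_{ij}$. The relations $se=s=es$ then show that $\phi^s_{ij}$ is independent of $i,j$, and we obtain the action.

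Given $U$, put $N_0=U^3$ and $N_b=U$ for every point $b$. Map $N_0$ to $N_{b_i}$ by $v_i$ and to $N_{s_{ij}}$ by $v_j-sv_i$. Let $N_l$ be the image of $N_0$ in $\bigoplus_{b\in l}N_b$. This diagram is admissible, because $v_3-uv_1=(v_3-sv_2)+s(v_2-tv_1)$, and it returns the given action.
\end{proof}

\section{Main result}\label{sec3}

\begin{theorem}\label{main}
Let $\Gamma$ be a finitely presented group and $X$ a projective variety. The group algebra $k\Gamma$ has a realization on $X$ if $\dim X\ge4$, and a full realization if $\dim X\ge6$.
\end{theorem}

\subsection{Curves and planes in $\PP^4$}

Let $\Pi$ be as in Construction \ref{dowling}. In $\PP^4$ choose two general lines $\lambda,\lambda'$ and a general plane $\Lambda_b$ for each point $b$ of $\Pi$. Two of these planes meet in one point, and $\lambda,\lambda'$ miss each other and all the planes. Next choose pairwise disjoint smooth rational curves $C_l$, one for each line $l$ of $\Pi$, which miss $\lambda\cup\lambda'$ and satisfy:
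\[
C_l\cap\Lambda_b\text{ is finite, and it is non-empty exactly when }b\in l .
\]
They can be chosen one at a time. Take a general map $\PP^1\to\PP^4$ of large degree through a prescribed general point of each $\Lambda_b$ with $b\in l$. By a dimension count it is an embedding, and away from the prescribed points it avoids any given closed subset of codimension at least two.

On $X^\circ=\PP^4\setminus\lambda$ consider the objects
\[
T_0=\OO,\qquad T_l=\OO_{C_l},\qquad T_b=\omega_{\Lambda_b}[2].
\]
For every $x\in\Pi$ we have
\begin{equation}\label{thin}
H^0(X^\circ,T_x)=k,\qquad H^{1}(X^\circ,T_x)=H^{-1}(X^\circ,T_x)=0 .
\end{equation}
For $x=0$ this holds because $\lambda$ has codimension three. Fix nonzero elements $1_x\in H^0(X^\circ,T_x)=\Hom(T_0,T_x)$, with $1_0=1$. If $l<b$, choose $q\in C_l\cap\Lambda_b$. Serre duality on $\Lambda_b$ gives a morphism $\OO_q\to\omega_{\Lambda_b}[2]$ which is bijective on $H^0$. Composing with $\OO_{C_l}\to\OO_q$ and rescaling, we obtain $T_l\to T_b$ sending $1_l$ to $1_b$. Thus $x\mapsto T_x$ is a functor $\Pi\to\Dp(X^\circ)$.

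Define heights by $h(0)=0$, $h(l)=1$ and $h(b)=2$.

\begin{lemma}\label{degrees}
Suppose $a\in\Hom(T_x,T_y[d])$ is nonzero and is not a scalar multiple of an identity. Then $1-d\le h(y)-h(x)$, and equality can hold only if $x\le y$.
\end{lemma}

\begin{proof}
If $\mathcal F,\mathcal F'$ are line bundles on smooth subvarieties $Z,Z'$, then $\Ext^i(\mathcal F,\mathcal F')=0$ for $i<\operatorname{codim}(Z\cap Z',Z')$, by depth. This gives the following lower bounds, where $b\ne b'$:
\[
\begin{array}{c|ccccccc}
(x,y)&(0,l)&(0,b)&(l,b)&(b,b')&(b,l)&(l,0)&(b,0)\\ \hline
d\ge&0&0&0&2&3&3&4
\end{array}
\]
The entry for $(0,b)$ uses the cohomology of $\omega_{\PP^2}$. For $x=y$ we have $d\ge1$. There are no morphisms between different $T_l$, or between $T_l$ and $T_b$ when $b\notin l$, since the supports are disjoint.
\end{proof}

\begin{prop}\label{prescribe}
For every functor $N$ from $\Pi$ to vector spaces there is $K\in\Dq(X^\circ)$ such that the functor $x\mapsto H_K(T_x)$ is isomorphic to $N$.
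\end{prop}

\begin{proof}
Let $\mathcal E$ be a strictly unital minimal $A_\infty$-model of the dg category on the objects $T_x$; see \cite[Chapter I]{Se} for this formalism. The $T_x^\vee$ are compact, so every left $\mathcal E$-module is quasi-isomorphic to $x\mapsto R\Gamma(X^\circ,K\otimes T_x)$ for some $K$ \cite[Section 4]{Ke}. It therefore suffices to extend $N$, placed in degree zero, to an $\mathcal E$-module.

For a composable sequence $\mathbf a=(a_r,\dots,a_1)$ of homogeneous morphisms, with $a_i$ going from $x_{i-1}$ to $x_i$, put $e(\mathbf a)=\sum(1-|a_i|)$. Call $\mathbf a$ \emph{increasing} if $x_0\le\dots\le x_r$. In a module, the operation $m(\mathbf a,-)$ has degree $1-e(\mathbf a)$. The module identity
\begin{equation}\label{ainfty}
\sum\pm\, m(a_r,\dots,m(a_j,\dots,a_i),\dots,a_1,v)
+\sum\pm\, m(a_r,\dots,a_{i+1},m(a_i,\dots,a_1,v))=0
\end{equation}
lies in degree $|v|+2-e(\mathbf a)$.

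Let $M$ be a strictly unital minimal model of the module $x\mapsto R\Gamma(X^\circ,T_x)$. If $e(\mathbf a)=1$, then by \eqref{thin} there is a scalar $c(\mathbf a)$ with $m^M(\mathbf a,1_{x_0})=c(\mathbf a)1_{x_r}$. Define
\[
m^N(\mathbf a,-)=c(\mathbf a)\,N(x_0\le x_r)
\]
if $\mathbf a$ is increasing and $e(\mathbf a)=1$, and let all other operations be zero. These operations are strictly unital, and the morphisms of our functor $\Pi\to\Dp(X^\circ)$ act as prescribed by $N$.

We verify \eqref{ainfty}. For degree reasons we may assume $e(\mathbf a)=2$, and by strict unitality we may assume that no $a_i$ is a multiple of an identity. Lemma \ref{degrees} gives
\[
2=e(\mathbf a)\le h(x_r)-h(x_0)\le2 .
\]
Hence equality holds in that lemma for every $a_i$, and $\mathbf a$ is increasing. So are all the sequences occurring in \eqref{ainfty}.

Now consider \eqref{ainfty} for $M$, with $v=1_{x_0}$. The inner element $m^M(a_i,\dots,a_1,1_{x_0})$ has degree $1-h(x_i)$. By \eqref{thin} it vanishes unless this degree is zero, just as the corresponding operation on $N$ does. The identity for $M$ is thus an equation among the scalars $c(\cdot)$. Multiplying that equation by $N(x_0\le x_r)$ gives the identity for $N$, term by term.
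\end{proof}

Regard the same diagram $T_x$ on $\PP^4$. Let $G$ be the direct sum of the cones of the maps (i)--(iii) of Construction \ref{dowling}, and put $P=T_{b_1}$. The diagram is admissible modulo $G$, so $\Gamma$ acts on $P$ in the quotient, and
\begin{equation}\label{unit}
\OO\in\langle G\oplus P\rangle .
\end{equation}
Given a representation $U$, apply Proposition \ref{prescribe} to $N^U$ and take the derived direct image under $X^\circ\subset\PP^4$. We obtain $K_U\in\Dq(\PP^4)$ with
\begin{equation}\label{KU}
H_{K_U}(G)=0,\qquad H_{K_U}(P)\cong U,\qquad H_{K_U}(\OO)\cong U^3,\qquad K_U\otimes\OO_\lambda=0 .
\end{equation}
In particular, $(G,P)$ is a realization of $k\Gamma$ on $\PP^4$.

If $i:\PP^4\to\PP^n$ is a linear embedding, then $(i_*G,i_*P)$ is a realization on $\PP^n$. Indeed, $H_{K}(i_*T)=H_{Li^*K}(T)$, and $Li^*$ is essentially surjective on $\Dq$ because $\PP^4$ is a retract of an open subset of $\PP^n$.

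\subsection{A full realization on projective space}

The objects $T_x$ do not generate. We use two extra coordinates to tie the missing line bundles to $\OO$.

\begin{prop}\label{full}
For $n\ge6$, the algebra $k\Gamma$ has a full realization on $\PP^n$.
\end{prop}

\begin{proof}
Write $R=k[x_0,\dots,x_4]\subset R[v,w]\subset R'$, where $R'$ is the homogeneous coordinate ring of $\PP^n$. By Beilinson's theorem \cite{Be}, $\Dp(\PP^n)$ is the homotopy category of bounded complexes of finite sums of $\OO,\dots,\OO(n)$. Moreover, $K\mapsto(R\Gamma(K(j)))_j$ identifies $\Dq(\PP^n)$ with the derived category of graded $R'$-modules concentrated in degrees $0,\dots,n$. The same holds for $\PP^4$ and $R$.

Put $\mu_0=v^2$, $\mu_1=vw^2$, $\mu_2=w^4$, and $J=(\mu_0,\mu_1,\mu_2)\subset R[v,w]$. As graded $R$-modules,
\[
R[v,w]=F\oplus J,\qquad F=R\cdot\{1,v,w,vw,w^2,w^3\},
\]
and $J/(v,w)J$ is free on the $\mu_j$. Define an exact functor $\Psi:\Dp(\PP^4)\to\Dp(\PP^n)$ by
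\[
\Psi(\OO(j))=\bigl[F_{j+2}\otimes\OO\longrightarrow\OO(j+2)\bigr],\qquad0\le j\le4,
\]
in cohomological degrees $-1,0$. Elements of $R$ act on both terms by multiplication, and we extend to complexes by totalization. Multiplication by $\mu_j$ defines a morphism $\mu_j:\OO\to\Psi(\OO(j))$ for $j=0,1,2$. Let $G'$ be the direct sum of
\[
\Psi\bigl(G\oplus\OO_\lambda(3)\oplus\OO_\lambda(4)\bigr),\quad
\cone(\mu_j)\ \ (j=0,1,2),\quad
\cone\bigl(F_1\otimes\OO\to\OO(1)\bigr),\quad
\OO(j)\ \ (7\le j\le n).
\]
We claim that $(G',\Psi P)$, with the induced action, is a full realization.

Put $\mathcal T=\langle G'\oplus\Psi P\rangle$. It contains $\Psi\OO$ by \eqref{unit}. The cones of the $\mu_j$ show that it contains $\OO$, and then $\Psi\OO(1)$ and $\Psi\OO(2)$. The Koszul resolutions of $\OO_\lambda(3)$ and $\OO_\lambda(4)$ give $\Psi\OO(3)$ and $\Psi\OO(4)$. By the definition of $\Psi$ we obtain $\OO(2),\dots,\OO(6)$. The remaining summands of $G'$ supply $\OO(1)$ and $\OO(7),\dots,\OO(n)$. Thus $\mathcal T=\Dp(\PP^n)$.

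Now let $U\ne0$ be a representation. The sheaf $\OO_{\lambda'}(-1)$ annihilates all $T_x$ and all twists of $\OO_\lambda$, but it annihilates neither $\OO(1)$ nor $\OO(2)$. Let $W$ be a complex with zero differential having, in every degree, the same sufficiently large infinite dimension. Put
\[
K=(K_U\oplus\OO_{\lambda'}(-1))\otimes W .
\]
By \eqref{KU}, this object annihilates $G\oplus\OO_\lambda(3)\oplus\OO_\lambda(4)$, and $H_K(P)\cong U\otimes W$. Also $R\Gamma(K(j))\cong W$ for $j=0,1,2$, since each of these is the tensor product of $W$ with a nonzero graded space of no larger dimension.

Represent $K$ by a complex $M$ of graded $R$-modules, reindexed to lie in degrees $2,\dots,6$, so that $M_{j+2}$ computes $R\Gamma(K(j))$. Choose quasi-isomorphisms $r_j:W\to M_{j+2}$ for $j=0,1,2$. Let $v,w$ act on $M$ by zero. There is then an $R[v,w]$-linear chain map $J\otimes W\to M$ sending $\mu_j\otimes u$ to $r_j(u)$. Let $E$ be the pushout of
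\[
R[v,w]\otimes W\longleftarrow J\otimes W\longrightarrow M,
\]
divided by its part in degrees greater than six. Let the other variables of $R'$ act by zero, and let $K'\in\Dq(\PP^n)$ correspond to $E$.

As a complex of $R$-modules, $E=(F\otimes W)_{\le6}\oplus M$. In particular $E_0=W$ and $E_1=F_1\otimes E_0$, and the cone of $F\otimes E_0\to E$ in degrees $2,\dots,6$ is quasi-isomorphic to $M$. Hence $H_{K'}\circ\Psi\cong H_K$, and $H_{K'}(\mu_j)$ is the bijection induced by $r_j$. It follows that $K'$ annihilates $G'$ and that $H_{K'}(\Psi P)\cong U\otimes W$.
\end{proof}

\subsection{Finite covers of projective space}

Finite surjective pullback does not reflect generation in general \cite[Example 3.18]{IO}. The next lemma implies that it does when the target is projective space. Its proof adapts the construction in \cite{Ma,IMW}.

\begin{lemma}\label{ulrich}
Let $\pi:X\to\PP^n$ be a finite surjective morphism. There is $K_0\in\Dq(X)$ such that $R\pi_*K_0\cong\OO\otimes W$ for a nonzero graded vector space $W$.
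\end{lemma}

\begin{proof}
Put $\mathcal L=\pi^*\OO(1)$. It suffices to prove that
\begin{equation}\label{notin}
\OO_X\notin\langle\mathcal L^{-1},\dots,\mathcal L^{-n}\rangle .
\end{equation}
Indeed, Lemma \ref{neeman} then gives $K_0$ annihilating these $n$ line bundles, with $W=R\Gamma(K_0)\ne0$. The cone of $\OO\otimes W\to R\pi_*K_0$ annihilates $\OO,\dots,\OO(-n)$, so it is zero.

We prove \eqref{notin} for any scheme finite and surjective over $\PP^n$, over any field. A construction of $\OO_X$ from the $\mathcal L^{-i}$ involves finitely many perfect complexes and morphisms. It spreads out, together with $\pi$, over a finitely generated $\mathbb Z$-algebra, and it specializes to a closed point. We may therefore assume that the characteristic is $p>0$.

The symmetrization map $(\PP^1)^n\to\PP^n$ is finite and surjective. After base change along it, we may assume that $\mathcal L=f^*\OO(1,\dots,1)$ for a finite surjection $f:X\to(\PP^1)^n$. Let $\mathrm{Fr}$ be the absolute Frobenius, put $\mathcal A=f^*\OO(1,2,\dots,n)$, and for $q=p^e$ set
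\[
h_q(T)=\dim H^*\bigl(X,L\mathrm{Fr}^{e*}(T\otimes\mathcal A)\bigr).
\]
The perfect complexes with $h_q(T)=O(q^{n-1})$ form a thick subcategory. It does not contain $\OO_X$, since $\mathcal A$ is ample. On the other hand, each $\mathcal F\in\Dp((\PP^1)^n)$ satisfies an estimate
\[
\dim H^*(\mathcal F(a_1,\dots,a_n))\le C\prod_j(1+|a_j|),
\]
because this holds for line bundles and defines a thick subcategory. Apply it to $\mathcal F=f_*\OO_X$ and $a_j=q(j-i)$. As $a_i=0$, we get $h_q(\mathcal L^{-i})=O(q^{n-1})$ for $1\le i\le n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Choose a finite surjection $\pi:X\to\PP^n$, a realization $(G,P)$ on $\PP^n$, and $K_0$ as in Lemma \ref{ulrich}. The projection formula gives
\[
H_{K_0\otimes L\pi^*K}(L\pi^*T)\cong H_K(T)\otimes W,
\]
naturally in $T$. Hence $(L\pi^*G,L\pi^*P)$ is a realization. For $n\ge6$ we start with a full one, and it remains full because finite pullback preserves generators \cite[Lemma 2.4]{IO}.
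\end{proof}

\subsection{Undecidability}\label{undec}

By the Novikov--Boone theorem \cite[Chapter 12]{Ro}, there is a finitely presented group $\Gamma_0$ with unsolvable word problem. Let $\Gamma$ be the free product of $\Gamma_0$ with the free group on $t,t'$. For a word $w$ in the generators of $\Gamma_0$, put
\[
\theta_w=(w-1)+t(w-1)t'\in k\Gamma .
\]

\begin{lemma}\label{word}
Let $(G,P)$ be a realization of $k\Gamma$, and let $C_w$ be a perfect complex whose image modulo $G$ is a shift of $\cone(\theta_w:P\to P)$. Then $P\in\langle G\oplus C_w\rangle$ if and only if $w=1$ in $\Gamma_0$.
\end{lemma}

\begin{proof}
If $w=1$, the cone is $P\oplus P[1]$. Suppose $w\ne1$. Let $U$ be the sum of countably many copies of the regular representation of $\Gamma_0$ and countably many trivial representations. The kernel, image and cokernel of $w-1$ on $U$ all have countably infinite dimension. For suitable identifications of the source and target with $U\oplus U$, we therefore have $w-1=\operatorname{diag}(1,0)$. Let $t'$ and $t$ exchange the two summands of the source and of the target, respectively. Then $\theta_w$ is bijective on $U$. The object $K$ attached to $U$ annihilates $G\oplus C_w$ but not $P$.
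\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
Fix a realization of $k\Gamma$ on $X$, full if $\dim X\ge6$. Each generator of $\Gamma$, and each inverse of a generator, is represented by a roof of chain maps $P\leftarrow P_s\to P$. These are finitely many fixed data. Roofs are composed and added by forming homotopy fibre products over $P$, which are explicit mapping cones. Thus $C_w$ can be computed from $w$.

By Lemma \ref{word}, an algorithm for membership would solve the word problem in $\Gamma_0$. When the realization is full, $G\oplus C_w$ generates exactly when $w=1$, so the same is true of an algorithm for generation.
\end{proof}

\section{Curves and surfaces}\label{sec4}

\subsection{Generation on curves}

The following algorithm is an effective reading of the reduction in \cite{EL}; see also \cite[Section 3]{Pi}.

\begin{proof}[Proof of Theorem \ref{thmB}(i)]
A perfect complex on $C$ is a sum of shifts of vector bundles and torsion sheaves, so we may replace it by a finite list of such sheaves. A thick subcategory contains the kernel, image and cokernel of every map between its sheaves.

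Torsion sheaves alone do not generate. A nonzero torsion sheaf together with a nonzero bundle $\mathcal E$ does generate. Indeed, their thick closure contains some $\OO_p$, hence all $\mathcal E(jp)$, and an object $K$ annihilating these has $K\otimes\mathcal E=0$.

Suppose the list consists of nonzero bundles. If there is a nonzero map between two different members, replace them by its kernel, image and cokernel, omitting zero terms. If torsion appears, answer yes. If a member has a nonzero non-invertible endomorphism, replace it by the kernel and the image. Such maps are found by linear algebra, and the thick closure does not change. The first operation lowers the total rank. The second preserves it and lengthens the list. Hence the process stops.

If it stops without producing torsion, every map between members is zero or invertible. Their iterated extensions are then closed under kernels and cokernels \cite[Lemma 3.8]{IO}. All objects of the thick closure have locally free cohomology, and the answer is no.
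\end{proof}

\subsection{Generation on a product of curves}

Let $C$ have genus $g\ge4$. Choose a point $p$ and general effective divisors $D,D'$ of degree $g$. Then $p,D,D'$ are pairwise disjoint and $h^0(D)=h^0(D')=1$. Put
\[
T_1=\OO_C,\qquad T_2=\OO_C(-p)[1],\qquad
\mathcal F_1=\OO_C(D),\qquad \mathcal F_2=\omega_C(p-D').
\]
The object $T_1\oplus T_2$ generates, since its thick closure contains $\OO_C$ and $\OO_p$. By Riemann--Roch, $H_{\mathcal F_i}(T_j)$ is $k$ in degree zero if $i=j$, and it vanishes otherwise.

Given vector spaces $N_1,N_2$, a class $\sum\xi_i\otimes f_i\in\Ext^1(\mathcal F_1,\mathcal F_2)\otimes\Hom(N_1,N_2)$ defines an extension
\begin{equation}\label{ext}
0\to\mathcal F_2\otimes N_2\to\mathcal K\to\mathcal F_1\otimes N_1\to0
\end{equation}
with $H_{\mathcal K}(T_j)=N_j$. Each $\beta\in\Hom(T_1,T_2)=H^1(\OO_C(-p))$ therefore induces a map $N_1\to N_2$, naturally in the extension. Comparison with the universal extension, where $N_1=k$ and $N_2=\Ext^1(\mathcal F_1,\mathcal F_2)^\vee$, shows that this map is $\sum\Phi(\beta,\xi_i)f_i$ for a bilinear form $\Phi$.

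\begin{lemma}\label{pairing}
The pairing $\Phi:\Hom(T_1,T_2)\times\Ext^1(\mathcal F_1,\mathcal F_2)\to k$ is perfect.
\end{lemma}

\begin{proof}
Both spaces have dimension $g$. Suppose $\Phi(-,\xi)=0$, and let $\mathcal E$ be the rank two extension with class $\xi$. The space $H^0(\mathcal E)$ is spanned by a lift $s$ of the canonical section of $\OO_C(D)$. The dual of $H^1(\mathcal E(-p))$ is spanned by a map $\phi:\mathcal E\to\omega_C(p)$ extending the inclusion of $\mathcal F_2$. By Serre duality, our assumption says that $\phi(s)=0$.

The sheaf $\mathcal E/(\ker\phi\oplus\mathcal F_2)$ is then a quotient of $\OO_C(D)/\OO_C$, so it is supported on $D$. It also embeds in $\omega_C(p)/\mathcal F_2$, so it is supported on $D'$. Hence it vanishes, and the extension splits.
\end{proof}

Make the same choices on $C'$, denoted with primes. Put $X=C\times C'$ and
\[
R=k\langle x,y,z\rangle,\qquad R'=k\langle x',y',z'\rangle,\qquad A=R\otimes R'.
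\]

\begin{lemma}\label{free}
The algebra $A$ has a full realization $(G_1,P)$ on $X$, with $P=\OO_X$ and $G_1$ a vector bundle.
\end{lemma}

\begin{proof}
By Lemma \ref{pairing}, we can choose $\beta_0,\dots,\beta_3$ and $\xi_0,\dots,\xi_3$ with $\Phi(\beta_i,\xi_j)=\delta_{ij}$. Invert $\beta_0\boxtimes\mathrm{id}_{T'_j}$ and $\mathrm{id}_{T_j}\boxtimes\beta'_0$ for $j=1,2$. Their cones are shifts of vector bundles. The four objects $T_i\boxtimes T'_j$, which together generate, become isomorphic to $P$. Let $x,y,z$ act by $\beta_0^{-1}\beta_i$ for $i=1,2,3$, and define the primed operators similarly. The two families commute, since morphisms on the two factors commute.

Let $\mathcal K$ be the extension \eqref{ext} with $N_1=N_2=R$, where $f_0,\dots,f_3$ are left multiplication by $1,x,y,z$. It is a sheaf of flat right $R$-modules. We have $R\Gamma(\mathcal K\otimes T_j)\cong R$, with $\beta_i$ acting by $f_i$. For an $A$-module $U$, put $K=(\mathcal K\boxtimes\mathcal K')\otimes_AU$. By the K\"unneth formula, $K$ annihilates $G_1$ and $H_K(P)\cong U$.
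\end{proof}

\begin{prop}\label{surface}
For every finitely presented group $\Gamma$, the algebra $k\Gamma$ has a full realization on $C\times C'$.
\end{prop}

\begin{proof}
We start from Lemma \ref{free} and invert finitely many further morphisms. First invert $(x\ \,y):P^2\to P$ and $(x'\ \,y')$. The components $x^*,y^*$ of the first inverse satisfy
\[
x^*x=y^*y=1,\qquad x^*y=y^*x=0,\qquad xx^*+yy^*=1 .
\]
These relations define the Leavitt algebra $L$ \cite{Le}. We obtain commuting actions on $P$ of the free product $L*k[z]$ and of its primed copy. Note that $L\cong L^2$ as a module, so $L\cong M_N(L)$ for all $N\ge1$.

Let $\Pi$ be the poset of $\Gamma$. Let $B$ be the path algebra of the quiver with one arrow $\alpha_l:0\to l$ for each line $l$, and denote its vertex idempotents by $\varepsilon_i$. Define $B'$ in the same way using the points. There is a surjection $L*k[z]\to L\otimes B$ extending the inclusion of $L$: identify $L\otimes B$ with $M_N(L\otimes B)$, and send $z$ to a diagonal matrix whose entries generate $1\otimes B$. Choose lifts $\sigma_i,\tau_i,g_i,f_l\in L*k[z]$ of
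\[
x\otimes\varepsilon_i+1\otimes(1-\varepsilon_i),\qquad
x^*\otimes\varepsilon_i+1\otimes(1-\varepsilon_i),\qquad
y\otimes\varepsilon_i,\qquad 1\otimes\alpha_l,
\]
respectively. Do the same for $B'$.

Invert all $\tau_i\sigma_i$ and $\tau'_j\sigma'_j$. Put $e_i=1-\sigma_i(\tau_i\sigma_i)^{-1}\tau_i$, and define $e'_j$ likewise. Primed and unprimed operators commute. Since $\sigma_i$ is a split monomorphism, $P\cong P\oplus e_iP$. Applying $\sigma'_j$ to $e_iP$ gives $e_iP\cong e_iP\oplus P_{ij}$, where $P_{ij}$ is the image of $e_ie'_j$. Thus these summands exist in the quotient, and
\begin{equation}\label{stable}
P\oplus P_{ij}\cong P .
\end{equation}
The operators $e_lf_l$ and $e'_bf'_b$ give commutative squares
\[
\begin{array}{ccc}
P_{00}&\longrightarrow&P_{l0}\\
\downarrow&&\downarrow\\
P_{0b}&\longrightarrow&P_{lb}.
\end{array}
\]
Invert $(e_ig_ie'_jg'_j)_{i,j}:P\to\bigoplus P_{ij}$. Invert $P_{0b}\to P_{lb}$ when $b\in l$, and $0\to P_{lb}$ otherwise. Then $N_0=P_{00}$, $N_l=P_{l0}$, $N_b=P_{0b}$ form a diagram on $\Pi$. Finally, invert the maps required for admissibility. By Lemma \ref{group}, the group $\Gamma$ acts on $N_{b_1}$, and every $P_{ij}$ is a finite sum of copies of $N_{b_1}$. So is $P$, and hence $N_{b_1}$ generates the quotient.

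Let $U$ be a representation. Extend $N^U$ to a $B\otimes B'$-module $\widehat N$ by putting $\widehat N_{lb}=N^U_b$ if $b\in l$ and $\widehat N_{lb}=0$ otherwise. Choose a nonzero $L$-module $V$, that is, a nonzero vector space with an isomorphism $V^2\cong V$. Then $V\otimes V\otimes\widehat N$ is an $A$-module. Let $K$ be the object attached to it in Lemma \ref{free}. On this module $\tau_i\sigma_i=1$ and $e_i=yy^*\otimes\varepsilon_i$, so
\[
H_K(P_{ij})=yV\otimes yV\otimes\widehat N_{ij}.
\]
Since $y:V\to yV$ is bijective, $H_K$ sends each of the morphisms inverted above to a bijection. It sends $N$ to $N^U\otimes yV\otimes yV$, as required.
\end{proof}

It remains to replace complexes by vector bundles. We use Cramer's rule and Higman's linearization, as in the theory of universal localization \cite{Co}.

\begin{proof}[Proof of Theorem \ref{thmB}(ii)]
First, the cone of a matrix $P^a\to P^b$ with entries in $A$ is, modulo $G_1$, a shift of a computable vector bundle. For a column $u$ and a row $v$, the matrices $M+uv$ and $\left(\begin{smallmatrix}M&u\\-v&1\end{smallmatrix}\right)$ have isomorphic cones. Use this to remove the last letter of a monomial in an entry, and repeat. We reach a matrix in which each row has its entries in the span of $1,x,y,z$ or in the span of $1,x',y',z'$. Compose each row with $\beta_0$ or $\beta'_0$ accordingly. The result is a morphism in $\Dp(X)$ from a trivial bundle to the shift by $[1]$ of a sum of line bundles. Its cone is the shift of the corresponding extension.

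Next, in any further quotient, call a morphism $P^a\to P^b$ \emph{rational} if it equals $us^{-1}v$ for matrices $u,s,v$ over $A$, with $s$ invertible in that quotient. Its cone is isomorphic to the cone of $\left(\begin{smallmatrix}s&v\\u&0\end{smallmatrix}\right)$. Sums, composites, block matrices and inverses of rational morphisms are rational, by the usual explicit formulas.

Every morphism inverted in Proposition \ref{surface} becomes rational after adding the identity of $P$ and applying \eqref{stable}. At each stage we may therefore replace its cone by a vector bundle. So $k\Gamma$ has a full realization $(G,N_{b_1})$ with $G$ a vector bundle.

Take $\Gamma$ as in Section \ref{undec}. Under $N_{b_1}\oplus P\cong P$, the morphism $\theta_w\oplus\mathrm{id}$ is an explicit polynomial in finitely many fixed rational endomorphisms of $P$. Hence we can compute from $w$ a vector bundle $C_w$ as in Lemma \ref{word}. The bundle $G\oplus C_w$ generates exactly when $w=1$.
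\end{proof}

\section{Finite families of line bundles}\label{sec5}

\subsection{Diagrams defined by line bundles}

Write $S$ as the blowup of $\PP^1\times\PP^1$ in two points not lying on a common ruling. Let $F,H$ be the classes of the two rulings and $E_x,E_y$ the exceptional curves. The line bundles
\begin{equation}\label{collection}
\OO(-H-F),\quad\OO(-H),\quad T_0=\OO(-F),\quad T_x=\OO(-E_x),\quad T_y=\OO(-E_y),\quad T_1=\OO
\end{equation}
form a full strong exceptional collection. Indeed, they generate $\OO_{E_x}$, $\OO_{E_y}$ and the pullback of $\Dp(\PP^1\times\PP^1)$. The required vanishings follow by pushing forward to $\PP^1\times\PP^1$, where $\OO(E_x)$ becomes $\OO$ and $\OO(-E_x)$ becomes the ideal of a point.

The endomorphism algebra of the last four bundles is the path algebra of the quiver
\[
Q:\qquad 0\to x\to1,\qquad 0\to y\to1,
\]
with no relation. The two paths from $0$ to $1$ are coordinates on the base of the pencil $|F|$. Each arrow $T_v\to T_{v'}$ vanishes on a $(-1)$-curve $D$, and its cokernel is $\OO(-H)|_D$. Therefore
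\begin{equation}\label{edge}
\cone(T_v\to T_{v'})\cong\OO(-H-D)[1]\quad\text{modulo }\OO(-H).
\end{equation}

\begin{lemma}\label{diagram}
Let $\mathcal C$ be a category given by finitely many objects, generating arrows and relations. There are an integer $r$, a finite set $\Sigma_0$ of line bundles on $S^r$, and line bundles $\mathcal M_c$ on $S^{r-1}$ indexed by the objects of $\mathcal C$, with the following properties.
\begin{enumerate}
\item Every $K$ annihilating $\Sigma_0$ determines a functor $N:\mathcal C\to\operatorname{Rep}(Q)$ with $N(c)_v=H_K(\mathcal M_c\boxtimes T_v)$. If $N=0$, then $K=0$.
\item Every functor $N$ arises from such a $K$, with these cohomology groups in degree zero.
\item Let $c$ be an object, $f$ a generating arrow, and $v$ a vertex of $Q$. Each of the following conditions is equivalent to $K$ annihilating one further line bundle: $N(c)_v=0$; the map $N(f)_v$ is bijective; a given arrow of $Q$ acts bijectively in $N(c)$.
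\item Let $f:c\to d$ be a generating arrow and $v\to v'$ an arrow of $Q$. Among those $K$ for which $N(d)_v=0$ and $N(c)_v\to N(c)_{v'}$ is injective, the same holds for exactness of $0\to N(c)_v\to N(c)_{v'}\to N(d)_{v'}\to0$.
\end{enumerate}
\end{lemma}

\begin{proof}
We first replace $\mathcal C$ by a poset. Add generators, including the identities $1_c$, so that every relation has the form $gf=h$, and include the relations $f1_c=f=1_df$. Form a two-dimensional cell complex with vertices $c_0,c_1,c_2$ for each object $c$, edges $f_{ij}:c_i\to d_j$ for each generator $f:c\to d$ and $i<j$, and a triangle with edges $f_{01},g_{12},h_{02}$ for each relation.

Let $\Delta$ be the set of pairs $(s,i)$, where $s$ is a cell and $i$ is the subscript of one of its vertices. Put $(s,i)\le(s',i')$ if $s'$ is a face of $s$ and $i\le i'$. Call this inequality \emph{marked} if $i=i'$, or if $s=s'$ is an edge $(1_c)_{ii'}$.

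A functor on $\Delta$ which inverts the marked inequalities yields maps $N(f_{ij})$ with $N(g_{12})N(f_{01})=N(h_{02})$. As in Lemma \ref{group}, the identities allow us to identify the three copies of each object and arrow, and we get a functor on $\mathcal C$. Conversely, a functor on $\mathcal C$ pulls back to such a functor on $\Delta$, and this construction recovers it.

Put $r=|\Delta|+1$. For $\sigma\subset\Delta$, let $\mathcal M_\sigma$ be the exterior product on $S^\Delta$ whose factor at $p$ is $T_1$ if $p\in\sigma$ and $T_x$ otherwise. Exterior products of \eqref{collection} form a full strong exceptional collection on $S^r$. Put into $\Sigma_0$ all its members except the $\mathcal M_\sigma\boxtimes T_v$ with $\sigma$ a non-empty chain. An object $K$ annihilating these members annihilates every exterior product with a factor $\OO(-H)$. It gives representations $N_\sigma$ of $Q$, functorial in the chain $\sigma$. By \eqref{edge}, bijectivity of $N_\sigma\to N_{\sigma\cup\{p\}}$ at a vertex is equivalent to $K$ annihilating a line bundle.

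Add to $\Sigma_0$ the line bundles which make this map bijective when $\sigma$ and $\sigma\cup\{p\}$ are non-empty chains with the same maximum. The maps
\[
N_{\{p\}}\longrightarrow N_{\{p,p'\}}\xleftarrow{\ \sim\ }N_{\{p'\}}\qquad(p<p')
\]
then define a functor on $\Delta$; compatibility with composition is checked on chains with three elements. Add also the line bundles which make it invert the marked inequalities, and put $\mathcal M_c=\mathcal M_{\{(c_0,0)\}}$. Since the collection is full, (i) follows.

For (ii), put $N_\sigma=N(\max\sigma)$ and extend by zero to the rest of the collection. This is a module over its endomorphism algebra, because a path between two retained members passes only through retained members. By tilting, the module corresponds to an object $K\in\Dq(S^r)$.

Each $N(f)$ is identified with a map $N_{\{p\}}\to N_{\{p,p'\}}$. So (iii) follows by using \eqref{edge} in at most one factor. Using it in the factor $p'$ and in the last factor simultaneously gives a line bundle which tests whether $f$ induces an isomorphism on the cones of $v\to v'$. This proves (iv).
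\end{proof}

\subsection{Proof of Theorem \ref{thmC}}

Consider the group generated by $a,b,c$ with relations $[a^mba^{-m},c]=1$ for $m\in\mathcal W$. It is an HNN extension of the free group on $a,b$, and by Britton's lemma these commutators are non-trivial for $m\notin\mathcal W$. By Higman's embedding theorem it is a subgroup of a finitely presented group $\Gamma$ \cite[Chapters 11 and 12]{Ro}. We construct a diagram in which one line bundle, depending on $m$, forces an operator $z$ to equal $a^m$.

Let $\mathcal C$ have objects $A,A^0,A^x,A^y,A^1,C^x,C^y,Z$, with the following generators and relations.
\begin{itemize}
\item The group $\Gamma*\langle z\rangle$ acts on $A$. There are endomorphisms $i,q$ of $A$ with $q\,[zbz^{-1},c]\,i=1$, and arrows $A\to Z\to A$ with composite $qi$.
\item There are arrows $j^v:A^1\to A^v$, $A^v\to A$ and $A^v\to C^v$ for $v=x,y$, and an arrow $A\to A^0$. The two composites $A^1\to A$ agree. Write $\pi^v:A^1\to C^v$ for the composite through $A^v$.
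\item There are endomorphisms $a^{-1},z$ of $A^1$, intertwined by $A^1\to A$ with those of the same name on $A$.
\item There are endomorphisms $u$ of $A^0,A^x,A^y,A^1$, commuting with both composites $A^v\to A^0$ and satisfying
\[
uj^x=j^xu,\qquad uj^y=j^ya^{-1}u,\qquad \pi^xu=\pi^xz,\qquad \pi^yu=\pi^y .
\]
\end{itemize}
Apply Lemma \ref{diagram}, and use the same letters for the objects and their images in $\operatorname{Rep}(Q)$. Enlarge $\Sigma_0$ to a finite set $\Sigma_1$ by adding line bundles for the following conditions.
\begin{itemize}
\item $Z=0$, and the arrows $0\to x$ and $0\to y$ act bijectively in $A$.
\item The maps $A^1\to A$, $A^x\to A$, $A^y\to A$ and $A\to A^0$ are bijective at the vertices in $\{1\}$, $\{x,1\}$, $\{y,1\}$ and $\{0,x,y\}$, respectively. The representations $A^1,A^x,A^y,A^0$ vanish at the other vertices.
\item For $v=x,y$, the representation $C^v$ vanishes away from the vertex $1$, and $K$ annihilates the line bundle of Lemma \ref{diagram}(iv) for $A^v\to C^v$ and $v\to1$.
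\end{itemize}
Under these conditions $A$ amounts to a pair of maps $x,y:A_0\to A_1$. Put
\[
\mathcal L_m=\mathcal M_A\boxtimes\OO(-(m+1)F).
\]
We claim that $\Sigma_1\cup\{\mathcal L_m\}$ generates if and only if $m\in\mathcal W$. The theorem follows by tensoring with $\mathcal L_0^{-1}$, with $\mathcal L$ the pullback of $\OO(-F)$ from the last factor.

Suppose $K$ annihilates $\Sigma_1$. Let $\overline K$ be the derived direct image of $K\otimes(\mathcal M_A\boxtimes\OO)$ on the base $\PP^1$ of the pencil $|F|$ of the last factor. Then $A_0=H^*(\overline K(-1))$ and $A_1=H^*(\overline K)$. The object $K$ annihilates $\mathcal L_m$ exactly when $\overline K\cong\OO(m)\otimes U$ for a graded vector space $U$. In that case
\begin{equation}\label{counter}
A_0=U^m,\quad A_1=U^{m+1},\quad
x(v_0,\dots,v_{m-1})=(v_0,\dots,v_{m-1},0),\quad
y(v_0,\dots,v_{m-1})=(0,v_0,\dots,v_{m-1}).
\end{equation}
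Conversely, if $A$ has this form and lies in degree zero, then $\overline K\cong\OO(m)\otimes U$ by Beilinson's theorem.

Assume that $K$ also annihilates $\mathcal L_m$. Every endomorphism of the pair \eqref{counter} acts diagonally through one endomorphism of $U$. Thus $\Gamma*\langle z\rangle$, $i$ and $q$ act on $U$, with $qi=0$. Since $x$ and $y$ are injective, Lemma \ref{diagram}(iv) identifies $\pi^x$ and $\pi^y$ with the last and first projections of $U^{m+1}$. The endomorphisms $u$ give operators $u_0$ on $A_0$ and $u_1$ on $A_1$ with
\[
u_1x=xu_0,\qquad u_1y=ayu_0 .
\]
Write $u_1=(u_{jk})_{0\le j,k\le m}$ with $u_{jk}\in\End(U)$. These equations give $u_{j+1,j+1}=au_{jj}$. The relations involving $\pi^y$ and $\pi^x$ give $u_{00}=1$ and $u_{mm}=z$. Therefore $z=a^m$ on $U$.

If $m\in\mathcal W$, it follows that $1=q[zbz^{-1},c]i=qi=0$ on $U$. Hence $U=0$, the whole diagram vanishes, and $K=0$. By Lemma \ref{neeman}, the set $\Sigma_1\cup\{\mathcal L_m\}$ generates.

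If $m\notin\mathcal W$, put $\gamma=[a^mba^{-m},c]\ne1$. Let $V$ have countably infinite dimension, put $U=k\Gamma\otimes V$, and fix a linear isomorphism $U\cong V$. Use it to define $i$ as the inclusion of the summand $1\otimes V$, and $q$ as the projection onto the summand $\gamma\otimes V$. Then $qi=0$ and $q\gamma i=1$. Define $A$ by \eqref{counter}, and put
\[
z=a^m,\qquad u_0=\operatorname{diag}(1,a,\dots,a^{m-1}),\qquad u_1=\operatorname{diag}(1,a,\dots,a^m).
\]
Take for the other objects the indicated subrepresentations and quotients, with $u$ acting by $a^{-1}u_1$ at the vertex $1$ of $A^y$. All relations and conditions hold. Lemma \ref{diagram}(ii) gives $K\ne0$ annihilating $\Sigma_1\cup\{\mathcal L_m\}$, so this set does not generate. \qed

\end{document}
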